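# On the admissible representations of Neretin pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible admissible representations of all Neretin pairs connected with the infinite symmetric group. This family contains the three Olshanski pairs treated by Okounkov and the Young subgroups treated by Nessonov. It also contains $(S(\infty)^n,\operatorname{diag}S(\infty))$ and $(S(n\infty),S(n)\wr S(\infty))$ for every $n$. We show that all these pairs are of type I, prove a Schur–Weyl duality conjectured by Neretin, and approximate every irreducible admissible representation by super tensor products.

**Contents**

0. Introduction
1. Modules and their tensor categories
2. Classification of irreducible admissible representations
3. Examples and approximation
4. Concluding remarks

## 0. Introduction

### 0.1 Characters and Olshanski pairs

Let $S(\infty)$ be the group of finitary permutations of $\mathbb N$. Its characters were found by Thoma [15], and the corresponding factor representations were constructed by Vershik and Kerov [16]. Olshanski [12] interpreted the characters as spherical functions and introduced the admissible representations of three pairs:

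$$(S(\infty)^2,\operatorname{diag}S(\infty)),\quad (S(2\infty),S(2)\wr S(\infty)),\quad (S(2\infty+1),S(2)\wr S(\infty)).$$

He developed the semigroup method, proved that these pairs are of type I, and constructed many irreducible representations. The classification was completed by Okounkov [11, Theorems 3 and 5]. An irreducible representation is given by a Thoma measure and a collection of Young diagrams, subject to certain inequalities.

A second classification is due to Nessonov [10]. It concerns $S(\infty)$ with a Young subgroup, and it was recently reproved by Devyatkova [1].

### 0.2 Neretin pairs and admissible representations

Neretin [6,7,8] found that the semigroup method applies to a much larger family of pairs, which we now define.

Fix at most countable sets $\Sigma$ of *colors* and $T$ of *types*. Vectors in $\mathbb Z^\Sigma$ and $\mathbb Z^T$ will always have finite support. A *colored set* is a set with a map to $\Sigma$, and all maps of colored sets preserve colors. For a finite colored set $S$, let $|S|\in\mathbb Z^\Sigma$ count its points of each color.

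Choose a finite colored set $\Omega_0$. For each $t\in T$ choose a nonempty finite colored set $B_t$ and a subgroup $L_t\subset\operatorname{Aut}(B_t)$. Put

$$\Omega=\Omega_0\sqcup\bigsqcup_t B_t\times\mathbb N .$$

The sets $B_t\times\{i\}$ are the *cells* of type $t$. Let $G$ be the group of finitary color-preserving permutations of $\Omega$. Let $K\subset G$ be generated by the permutations of cells of equal type and by the copies of $L_t$ in the cells. We call $(G,K)$ a *Neretin pair*.

For $m\in\mathbb Z_+^T$, let $\Omega_m$ consist of $\Omega_0$ and the first $m_t$ cells of each type $t$. Let $K_m\subset K$ be its pointwise stabilizer. A unitary representation of $G$ in $H$ is *admissible* if $\bigcup_m H^{K_m}$ is dense in $H$.

The Olshanski pairs have one type, with two points in a cell. In Nessonov's case there is one color, and the cells are points. As far as we know, not even the spherical representations have been classified for $S(\infty)^3$ with the diagonal subgroup, or for $S(3\infty)$ with the subgroup $S(3)\wr S(\infty)$. For the first of these pairs, Neretin [8, §3] gives constructions of spherical representations and states a conjecture about their complete list.

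### 0.3 The problem and the results

We describe the irreducible admissible representations of an arbitrary Neretin pair. The construction below extends the tensor constructions of [12,16] and [6,8].

A *super Hilbert space* is a $\mathbb Z/2$-graded Hilbert space. Tensor factors are permuted with the usual sign rule. A *species* $W$, in the terminology of Joyal [3], assigns a super Hilbert space $W[I]$ to each nonempty finite colored set $I$, functorially with respect to bijections. Put

$$\mathcal F[S]=\bigoplus_{P}\ \bigotimes_{I\in P}W[I],\qquad \mathcal F[\emptyset]=\mathbb C ,$$

where $P$ runs over the partitions of $S$ into nonempty *blocks*. There is an obvious isometric product $\mathcal F[S]\otimes\mathcal F[S']\to\mathcal F[S\sqcup S']$.

**Definition.** A *vacuum* $\xi$ is a species $W$ together with even $L_t$-invariant unit vectors $\xi_t\in\mathcal F[B_t]$. It is *minimal* if no proper closed graded subspecies gives spaces $\mathcal F[B_t]$ containing all the $\xi_t$. An *isomorphism* $u:\xi\to\xi'$ is an even unitary isomorphism of species such that $u\xi_t=\chi_t(u)\xi'_t$ for some scalars $\chi_t(u)$.

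Let $Q=Q(\xi)$ be the automorphism group of $\xi$, with the strong operator topology. For $\zeta$ in the torus $\mathbb T^\Sigma$, the scalars $\zeta^{|I|}$ on $W[I]$ form a central element of $Q$. In an irreducible representation $\tau$ of $Q$ this element acts by $\zeta^{\deg\tau}$, which defines $\deg\tau\in\mathbb Z^\Sigma$.

Let $\lambda=(\lambda_c)_{c\in\Sigma}$ be a family of Young diagrams, almost all empty, and let $|\lambda|\in\mathbb Z^\Sigma$ be the vector of their sizes. If $|A|=|\lambda|$, let $V_\lambda[A]$ be the corresponding irreducible representation of $\operatorname{Aut}(A)$, regarded as even. Otherwise let $V_\lambda[A]=0$. Put

$$\mathcal F_\lambda[S]=\bigoplus_{A\subset S}\mathcal F[S\setminus A]\otimes V_\lambda[A],\qquad H(\xi,\lambda)=\varinjlim_m\mathcal F_\lambda[\Omega_m].$$

The embeddings multiply by $\xi_t$ on each new cell of type $t$.

The group $G$ acts in $H(\xi,\lambda)$ by permuting points. There is a commuting action of $Q$. Namely, $u$ acts on $\mathcal F_\lambda[\Omega_m]$ through the factors $W[I]$, with the additional scalar $\chi(u)^{-m}=\prod_t\chi_t(u)^{-m_t}$. Denote by $\pi(\xi,\lambda,\tau)$ the representation of $G$ in $\operatorname{Hom}_Q(\tau,H(\xi,\lambda))$.

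Our **main result** is the following.

**Theorem 1.** *Let $(G,K)$ be any Neretin pair.*

1. *For a minimal vacuum $\xi$, the group $Q(\xi)$ is compact. For an irreducible representation $\tau$ of this group, $\pi(\xi,\lambda,\tau)$ is nonzero if and only if*
$$\deg\tau+|\lambda|=|\Omega_0|. \tag{0.1}$$
*In that case it is irreducible and admissible.*
2. *Let $\xi$ run over the isomorphism classes of minimal vacua, and let $(\lambda,\tau)$ run over the solutions of (0.1). Then the list of the $\pi(\xi,\lambda,\tau)$ contains every irreducible admissible representation exactly once.*
3. *Every admissible factor representation is a multiple of an irreducible one. Thus the pair is of type I.*

In Section 2.5 we deduce the list of spherical functions and the duality conjectured in [9, §5]. In Section 3 we recover the parameters of [10,11] and prove the approximation theorem.

The proof replaces Olshanski's semigroup by a symmetric tensor category. The Doplicher–Roberts theorem [2], applied to its dualizable objects, produces the group $Q$. McNamara and Wang [4] used that theorem in a similar way to reconstruct field theories from reflection positive partition functions; see also [14,17] for related results on graph parameters.

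In [4] the category is generated by dualizable objects. Ours is not, and the main point is to control the remaining objects (Lemma 2). They account for $\lambda$ and for the blocks with more than one point.

## 1. Modules and their tensor categories

### 1.1 Modules

This section is a version of the multiplicativity theorems of Olshanski [12] and Neretin [7]. We need a slightly different form, so we include the proof.

An *object* is a pair $x=(S,m)$, where $S$ is a finite colored set and $m\in\mathbb Z^T$. Put

$$(S,m)\otimes(S',m')=(S\sqcup S',m+m'),\qquad \mathbf 1=(\emptyset,0),\qquad \deg x=|S|-\sum_t m_t|B_t|.$$

We write $S$ for $(S,0)$ and $x\setminus A$ for $(S\setminus A,m)$. Canonical bijections between disjoint unions are suppressed. Let $\delta_t$ be the standard basis of $\mathbb Z^T$.

**Definition.** A *module* $M$ consists of Hilbert spaces $M(S,m)$, a unitary action of the bijections between the sets $S$, and isometries

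$$a_\beta:M(S\setminus\beta B_t,m)\to M(S,m+\delta_t),$$

one for each injection $\beta:B_t\to S$. These isometries must be compatible with bijections and satisfy

$$a_{\beta l}=a_\beta\ \ (l\in L_t),\qquad a_\beta a_{\beta'}=a_{\beta'}a_\beta,\qquad a_\beta^*a_{\beta'}=a_{\beta'}a_\beta^*, \tag{1.1}$$

where $\beta,\beta'$ are of arbitrary types and have disjoint images.

Submodules and maps of modules must respect the bijections, the $a_\beta$, and the $a_\beta^*$. All these operators preserve the degree. The group $G$ acts in

$$H_M=\varinjlim_m M(\Omega_m,m).$$

**Proposition 1.** *The functor $M\mapsto H_M$ is an equivalence between modules concentrated in degree $|\Omega_0|$ and admissible representations. Moreover, $H_M^{K_m}=M(\Omega_m,m)$.*

*Proof.* For $x=(S,m)$ of degree $|\Omega_0|$, put

$$\Omega^x=S\sqcup\bigsqcup_t B_t\times\{i\in\mathbb Z: i>m_t\}.$$

Let $K^x$ be the analog of $K$ for this set; it fixes $S$ pointwise. Any two of the sets $\Omega^x$ are related by a bijection that is the identity outside a finite set. Such bijections form a connected groupoid with vertex group $G$. Hence a representation $H$ of $G$ extends, uniquely up to isomorphism, to a representation $x\mapsto H^x$ of the groupoid.

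Given an admissible $H$, put $M(x)=(H^x)^{K^x}$, and put $M(x)=0$ in all other degrees. Let $a_\beta$ be induced by the bijection that maps the first cell of type $t$ onto $\beta B_t$. The first two relations in (1.1) are clear.

To prove the third, enlarge $K^x$ to groups $K_\beta$, $K_{\beta'}$, $K_{\beta\beta'}$ by treating the image of $\beta$, of $\beta'$, or of both as additional cells. Their spaces of invariants are the ranges of $a_\beta$, $a_{\beta'}$, $a_\beta a_{\beta'}$. Let $s_j\in K_\beta$ exchange the image of $\beta$ with the $j$-th cell of the same type, and let $v$ be $K_{\beta'}$-invariant.

If $k\in K_{\beta\beta'}$, then $s_jks_j\in K_{\beta'}$ for large $j$, so $ks_jv=s_jv$. Thus any weak limit point $v'$ of the sequence $s_jv$ is $K_{\beta\beta'}$-invariant. Also $v-v'$ is orthogonal to the $K_\beta$-invariants, so $v'=a_\beta a_\beta^*v$. It follows that

$$a_\beta a_\beta^*\,a_{\beta'}a_{\beta'}^*=a_\beta a_{\beta'}a_\beta^*a_{\beta'}^*.$$

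Cancelling the outer factors gives the third relation. Admissibility means that $H_M=H$.

Conversely, given $M$, let $H^x$ be the inductive limit of the spaces $M(S\sqcup D,n)$. Here $n\ge m$, and $D$ is the union of the cells with $m_t<i\le n_t$. The groupoid acts on these limits, and $M(x)\subset (H^x)^{K^x}$ by the first two relations.

Let $p_n$ be the projection onto $M(S\sqcup D,n)$. Let $k_n\in K^x$ exchange the cells of $D$ with the next $n-m$ cells. The third relation gives $p_nk_np_n=p_m$. Hence, for a $K^x$-invariant vector $v$,

$$\|p_mv\|^2=\langle k_np_nv,p_nv\rangle\longrightarrow\|v\|^2 .$$

So $M(x)=(H^x)^{K^x}$. The two constructions are functorial and mutually inverse. ∎

### 1.2 The category attached to a central character

A *word* $f:x\to y$ is a formal composition of bijections and of symbols $a_\beta$, $a_\beta^*$. Carrying an object $z$ along untouched gives a word $f\otimes1_z$. By (1.1) and compatibility with bijections, in every module

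$$(f\otimes1)(1\otimes g)=(1\otimes g)(f\otimes 1).$$

In particular, for a word $f:\mathbf 1\to\mathbf 1$, the operators $f\otimes 1_z$ form a central element of $\operatorname{End}M$. If all these elements are scalars $\varphi(f)$, we call $M$ a *$\varphi$-module* and $\varphi$ its *central character*. This is always so when $\operatorname{End}M$ is a factor.

Fix the central character $\varphi$ of a nonzero module. Let $U$ be the direct sum of the cyclic $\varphi$-modules, one from each isomorphism class. Let $\mathcal C(x,y)$ be the $\sigma$-weakly closed span of the words in $B(U(x),U(y))$.

Every $\varphi$-module embeds in a multiple of $U$. It therefore carries a normal $*$-representation of the category $\mathcal C$, and module maps commute with $\mathcal C$. Applying this to the $\varphi$-module $U(\,\cdot\otimes z)$ defines $f\otimes1_z$ for every morphism $f$. The identities valid for words extend by separate $\sigma$-weak continuity. Thus $\mathcal C$ is a symmetric tensor $W^*$-category with $\mathcal C(\mathbf 1,\mathbf 1)=\mathbb C$.

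We adjoin to $\mathcal C$ finite direct sums and images of projections, and extend all $\varphi$-modules to the new objects. The original objects $(S,m)$ will be called *basic*. Put $\ell_t=(\emptyset,-\delta_t)$, and let $a_t:\ell_t\to B_t$ be the isometry attached to the identity map of $B_t$.

### 1.3 An example: Fock modules

Let $\xi$ be a vacuum. Put $\mathcal F_\lambda(S,m)=\mathcal F_\lambda[S]$, and let $a_\beta$ be multiplication by $\beta\xi_t$. The adjoint $a_\beta^*$ kills the summands in which $\beta B_t$ is not a union of blocks of $S\setminus A$. On the other summands it is contraction with $\beta\xi_t$. The relations (1.1) follow. We write $\mathcal F$ for $\mathcal F_\emptyset$.

For a word $f:x\to y$ we have

$$(f\otimes1_z)(v\cdot w)=(fv)\cdot w,\qquad v\in\mathcal F(x),\ w\in\mathcal F_\lambda(z), \tag{1.2}$$

since this holds for the generators. Taking $x=y=\mathbf 1$ shows that $\mathcal F_\lambda$ has a central character $\varphi_\xi$, independent of $\lambda$. By normality, (1.2) holds for all morphisms of the corresponding category $\mathcal C$, and the product extends to all its objects.

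The operators $\chi(u)^{-m}u$ on $\mathcal F_\lambda(S,m)$ define an action of $Q$ by module automorphisms.

## 2. Classification of irreducible admissible representations

### 2.1 Rigid objects and contractions

An object is *rigid* if it has a dual. In a tensor $C^*$-category with simple unit, a rigid object has a finite-dimensional endomorphism algebra [2]. Hence it is a finite sum of simple objects.

Following Stolz and Teichner [13], we call $f:x\to y$ *thick* if

$$f=(d\otimes1_y)(1_x\otimes b)\quad\text{for some}\quad b:\mathbf 1\to z\otimes y,\ \ d:x\otimes z\to\mathbf 1 .$$

A composition with one thick factor is thick. By the symmetry, the adjoint of a thick morphism is thick. Let $r_x$ be the supremum of the thick projections in $\mathcal C(x,x)$.

**Lemma 1.**

*a) An object $x$ is rigid if and only if $1_x$ is thick.*

*b) Every $f:x\to y$ satisfies $fr_x=r_yf$. If $f$ is thick, then $f=r_yf$.*

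*c) We have $r_x=\sum_iw_iw_i^*$, where the $w_i:\rho_i\to x$ are isometries with orthogonal ranges and the $\rho_i$ are simple and rigid.*

*Proof.* a) Necessity is clear. Suppose that $(d\otimes1)(1\otimes b)=1_x$, and put $q=(1_z\otimes d)(b\otimes1_z)$. Then $(q\otimes1)b=b$ and $d(1\otimes q)=d$, whence $q^2=q$. The restrictions of $b$ and $d$ to the image of $q$ satisfy both duality equations.

b) Let $f$ be thick. The spectral projection of $ff^*$ for $[\varepsilon,\infty)$ is a multiple of $ff^*$, so it is thick. Letting $\varepsilon\to0$ gives $f=r_yf$.

For arbitrary $f$, apply this to $fp$, where $p$ is any thick projection. We get $fr_x=r_yfr_x$. The same argument for $f^*$ gives $r_yf=r_yfr_x$.

c) Take a maximal orthogonal family of thick projections, with sum $r$. If $(r_x-r)p\ne0$ for some thick projection $p$, then a spectral projection of $(r_x-r)p(r_x-r)$ enlarges the family. So $r=r_x$. By a), the image of each projection in the family is rigid, and we split it into simple objects. ∎

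The rigid objects form a tensor subcategory $\mathcal R$, closed under sums, subobjects, and duals. Every morphism out of a rigid object is thick.

**Lemma 2.** *Let $\rho,\sigma$ be rigid, and let $f:\rho\to y\otimes z$ and $g:\sigma\to x\otimes y$. Consider the contraction*

$$c=(g^*\otimes1_z)(1_x\otimes f):\ x\otimes\rho\to\sigma\otimes z .$$

*Then*

*a) $c=(1_\sigma\otimes r_z)\,c=c\,(r_x\otimes1_\rho)$;*

*b) $(1_y\otimes r_z)f=(r_y\otimes r_z)f$.*

*Proof.* a) By duality, $f$, $g^*$, and $c$ correspond to morphisms

$$\tilde f:\mathbf 1\to\bar\rho\otimes y\otimes z,\qquad \tilde g:\bar\sigma\otimes x\otimes y\to\mathbf 1,\qquad \tilde c:\bar\sigma\otimes x\otimes\rho\to z .$$

We have $\tilde c=(d\otimes1_z)(1\otimes\tilde f)$, where $d$ is the evaluation $\rho\otimes\bar\rho\to\mathbf 1$ followed by $\tilde g$. So $\tilde c$ is thick, and $\tilde c=r_z\tilde c$. This is the first equality. The second is the first one for $c^*$, with the roles of $f$ and $g$ exchanged.

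b) Write $r_z=\sum w_iw_i^*$ as in Lemma 1c. The morphism $(1\otimes w_i^*)f$ corresponds by duality to a morphism $\rho\otimes\bar\rho_i\to y$, which is fixed by $r_y$. Hence $(1\otimes w_i^*)f=(r_y\otimes w_i^*)f$. Multiply by $1\otimes w_i$ and sum over $i$. ∎

Let $I$ be a nonempty finite colored set and let $\rho$ be rigid. Call $f:\rho\to I$ *primitive* if $(r_J\otimes r_{I\setminus J})f=0$ for every nonempty proper subset $J\subset I$.

**Corollary.** *Let $f:\rho\to I$ be primitive, and let $g:\sigma\to J$ with $\sigma$ rigid. If $I\cap J\neq\emptyset$ and $I\not\subset J$, then*

$$(g^*\otimes1_{I\setminus J})(1_{J\setminus I}\otimes f)=0. \tag{2.1}$$

Indeed, by a) we may replace $f$ by $(1_{I\cap J}\otimes r_{I\setminus J})f$, and this vanishes by b).

### 2.2 Existence of the vacuum

A *fiber functor* on $\mathcal R$ is a symmetric tensor $*$-functor, with unitary structure maps, to the category of finite-dimensional super Hilbert spaces and even operators. We use the following theorem.

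**Theorem** (Doplicher–Roberts [2]; see also [5]). *Let $\mathcal R$ be a symmetric tensor $C^*$-category with direct sums, subobjects, duals, and $\operatorname{End}\mathbf 1=\mathbb C$. Then $\mathcal R$ has a fiber functor $E$, unique up to a unitary tensor isomorphism. The group of unitary tensor automorphisms of $E$ is compact, and $E$ is an equivalence of $\mathcal R$ with the category of finite-dimensional unitary representations of this group.*

**Proposition 2.** *Every central character has the form $\varphi_\xi$ for a minimal vacuum $\xi$.*

*Proof.* Let $E$ be a fiber functor on $\mathcal R$. For a simple rigid $\rho$, the space $\mathcal C(\rho,x)$ is a Hilbert space, with $g^*f=\langle f,g\rangle1_\rho$. Put

$$\mathcal A(x)=\bigoplus_\rho\mathcal C(\rho,x)\otimes E(\rho), \tag{2.2}$$

where $\rho$ runs over the simple rigid objects up to isomorphism. Morphisms act by composition, so $\mathcal A$ is a $\varphi$-module.

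Let now $\rho$ be any rigid object. A morphism $f:\rho\to x$ and a vector $e\in E(\rho)$ define a vector $[f,e]\in\mathcal A(x)$, by splitting $\rho$ into simple objects. These vectors satisfy

$$\langle[f,e],[g,e']\rangle=\langle E(g^*f)e,e'\rangle .$$

Hence $[f,e]\cdot[g,e']=[f\otimes g,e\otimes e']$ defines an isometric product $\mathcal A(x)\otimes\mathcal A(y)\to\mathcal A(x\otimes y)$. It is natural, associative, and supercommutative. By Lemma 1, its range is the range of $r_x\otimes r_y$.

Let $W_E[I]\subset\mathcal A(I)$ be the orthogonal complement of all products $\mathcal A(J)\cdot\mathcal A(I\setminus J)$, where $J$ is a nonempty proper subset of $I$. It is the closed span of the vectors $[f,e]$ with $f$ primitive. We claim that multiplication is a unitary map

$$\bigoplus_P\bigotimes_{I\in P}W_E[I]\longrightarrow\mathcal A(S). \tag{2.3}$$

It is isometric on each summand, and it has dense range by induction on the number of points of $S$.

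If $P\ne P'$, there are blocks $I\in P$ and $J\in P'$ that intersect and are distinct. Exchanging $P$ and $P'$ if necessary, assume that $I\not\subset J$. For primitive morphisms $f_{I'}$ and $g_{J'}$, the composition

$$\Big(\bigotimes_{J'\in P'}g_{J'}\Big)^*\Big(\bigotimes_{I'\in P}f_{I'}\Big)$$

factors through $(g_J^*\otimes1)(f_I\otimes1)$, which is zero by (2.1). So different summands have orthogonal images, and the claim follows.

The objects $(\emptyset,m)$ are invertible, and the symmetry is the identity on their squares. Therefore the spaces $E(\emptyset,m)$ are even lines. Choose unit vectors $\epsilon_t\in E(\ell_t)$ and put

$$\xi_t=[a_t,\epsilon_t]\in\mathcal A(B_t).$$

This is an even $L_t$-invariant unit vector. Multiplication by $\prod_t\epsilon_t^{m_t}$ identifies $\mathcal A(S,m)$ with $\mathcal A(S)$ and turns $a_\beta$ into multiplication by $\beta\xi_t$. Thus $\mathcal A$ is the Fock module of the vacuum $(W_E,\xi_t)$.

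Finally, intersect all subspecies of $W_E$ whose spaces $\mathcal F[B_t]$ contain the $\xi_t$. Intersections of closed subspaces commute with Hilbert tensor products, so we obtain a minimal vacuum. Its Fock module is a submodule of $\mathcal A$ and therefore has central character $\varphi$. ∎

### 2.3 Uniqueness of the vacuum and the group $Q$

Let $\xi$ be any minimal vacuum, and let $\mathcal C$ be the category of $\varphi_\xi$.

**Lemma 3.** *For a rigid $\rho$ and any object $z$, the product*

$$\mathcal F(\rho)\otimes\mathcal F_\lambda(z)\to\mathcal F_\lambda(\rho\otimes z)$$

*is unitary.*

*Proof.* It is an isometry, and we may assume that $z$ is basic. The object $\rho$ is the image of a projection in a sum of basic objects, and the matrix entries of this projection are thick. By (1.2), it suffices to prove that for a thick $f:x\to y$ between basic objects, the range of $f\otimes1_z$ lies in $\mathcal F(y)\cdot\mathcal F_\lambda(z)$.

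Splitting $f$ into a finite sum, we may assume that

$$f=(d\otimes1_y)(1_x\otimes b),\qquad b:\mathbf 1\to y'\otimes y,\quad d:x\otimes y'\to\mathbf 1,$$

with $y'$ basic. By (1.2), $b$ acts as multiplication by a vector of $\mathcal F(y'\otimes y)$. It produces only summands in which the points of $y'\otimes y$ form a union of blocks.

Likewise, $d$ acts as the adjoint of multiplication by a vector of $\mathcal F(x\otimes y')$. It keeps only summands in which the points of $x\otimes y'$ form a union of blocks, and it removes these blocks. In what remains, the points of $y$ form a union of blocks. (The set $A$ is not counted as a block.) ∎

By Lemma 3 with $\lambda=\emptyset$, the restriction $E$ of $\mathcal F$ to $\mathcal R$ is a tensor functor. Its values are dualizable Hilbert spaces, hence finite-dimensional. So $E$ is a fiber functor. Let $\mathcal A$ be the corresponding module (2.2).

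**Lemma 4.** *The map $[f,e]\mapsto fe$ is a unitary isomorphism of modules $\mathcal A\to\mathcal F$, and it respects products.*

*Proof.* It is clearly an isometric map of modules, and it respects products by (1.2). Regard it as an inclusion. Its range contains $\xi_t=a_t1$. In view of (2.3) and the minimality of $\xi$, it remains to show that $W_E[I]\subset W[I]$.

Let $w=fe$, where $f:\rho\to I$ is primitive and $e$ is homogeneous. Let $I=I_1\sqcup I_2$ with both parts nonempty. Write the component of $w$ in $\mathcal F[I_2]\cdot\mathcal F[I_1]$ as $\sum_k u_k\cdot y_k$. Here the $y_k\in\mathcal F[I_1]$ are homogeneous and orthonormal, and the $u_k$ are homogeneous.

Take a disjoint copy $I_1'$ of $I_1$. Let $y_k'\in\mathcal F[I_1']$ and $w'\in\mathcal F[I_1'\sqcup I_2]$ be the copies of $y_k$ and $w$. Applying (2.1) to $f$ and its copy gives

$$\langle y_k'\cdot w,\ w'\cdot y_k\rangle=0\quad\text{in }\mathcal F[I_1'\sqcup I_2\sqcup I_1].$$

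A partition contributes to this inner product only if both $I_1$ and $I_1'$ are unions of its blocks. So the inner product equals $\pm\|u_k\|^2$, and all the $u_k$ vanish. Thus $w$ is orthogonal to all proper products, which means that $w\in W[I]$. ∎

**Proposition 3.** *Minimal vacua with the same central character are isomorphic, and the group $Q=Q(\xi)$ is compact. The map $\rho\mapsto\mathcal F(\rho)$ is a bijection from the classes of simple rigid objects to the classes of irreducible representations of $Q$. For such $\rho$ and any $x$,*

$$\mathcal C(\rho,x)=\operatorname{Hom}_Q(\mathcal F(\rho),\mathcal F(x)). \tag{2.4}$$

*Proof.* Let $\xi,\xi'$ be minimal vacua with the same central character. We claim that the following are the same thing:

1. isomorphisms of vacua $\xi\to\xi'$;
2. even unitary isomorphisms of modules $\mathcal F\to\mathcal F'$ that respect products;
3. unitary tensor isomorphisms $E\to E'$.

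An isomorphism $u$ in (1) gives the map $\chi(u)^{-m}u$ in (2). Conversely, a map in (2) carries $W$ onto $W'$, because these are the orthogonal complements of the proper products. It acts on $\mathcal F(\ell_t)=\mathbb C$ by some scalar $\chi_t$, so it carries $\xi_t=a_t1$ to $\chi_t\xi_t'$. By multiplicativity it equals $\chi^{-m}u$.

A map in (2) restricts to a map in (3). By Lemma 4, a map $\eta$ in (3) has the unique extension $[f,e]\mapsto[f,\eta e]$. This proves the claim.

The Doplicher–Roberts theorem now shows that $\xi\cong\xi'$. Taking $\xi'=\xi$ identifies $Q$ with the compact group $\operatorname{Aut}E$. The latter acts on (2.2) through the factors $E(\rho)$. Hence the bijection $\operatorname{Aut}E\to Q$ is continuous, and so it is a homeomorphism. It also follows that (2.2) is the isotypic decomposition of $\mathcal F(x)$, which gives (2.4). ∎

### 2.4 Irreducible modules

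Keep $\xi$ fixed. Let $\rho$ be simple and rigid, and let $\tau=\mathcal F(\rho)$. Consider the module

$$M_{\lambda,\tau}=\operatorname{Hom}_Q(\tau,\mathcal F_\lambda).$$

By (2.4), for $x=(S,m)$,

$$M_{\lambda,\tau}(x)=\bigoplus_{A\subset S}\mathcal C(\rho,x\setminus A)\otimes V_\lambda[A]. \tag{2.5}$$

The operator $a_\beta$ acts by composition in the first factor. So does $a^*_\beta$, except that it kills the summands in which $A$ meets the image of $\beta$.

**Proposition 4.** *The modules $M_{\lambda,\tau}$ are nonzero, irreducible, and pairwise non-isomorphic. Every $\varphi_\xi$-module is a direct sum of such modules.*

*Proof.* For a simple rigid $\sigma$, Lemma 3 gives

$$M_{\lambda,\tau}(\sigma\otimes S)=\operatorname{Hom}_Q\big(\tau,\mathcal F(\sigma)\otimes\mathcal F_\lambda[S]\big).$$

This space is zero unless $|S|\ge|\lambda|$ in every color. If $|S|=|\lambda|$, it is $V_\lambda[S]$ for $\sigma\cong\rho$ and zero otherwise. Hence the module is nonzero and determines $\lambda$ and $\tau$.

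Let $|A|=|\lambda|$. The space $M_{\lambda,\tau}(\rho\otimes A)=V_\lambda[A]$ is irreducible under $\operatorname{Aut}(A)$. It generates the module, because the element $f\otimes v$ of (2.5) is the image of $v$ under $f\otimes1_A$. Given a submodule, either it or its orthogonal complement contains this space. So the module is irreducible.

Now let $M$ be any nonzero $\varphi_\xi$-module. It suffices to embed some $M_{\lambda,\tau}$ in $M$.

Every basic object is the product of a rigid object $(\emptyset,m)$ and a set. So there are a simple rigid $\rho$ and a set $A$ with $M(\rho\otimes A)\ne0$. Choose them so that $A$ has as few points as possible. Then

$$r_J\otimes 1=0\ \text{ on }M(\rho\otimes A)\quad\text{for every nonempty }J\subset A. \tag{2.6}$$

Indeed, $r_J=\sum w_iw_i^*$, and $w_i^*\otimes1$ maps this space to $M(\rho\otimes\rho_i\otimes(A\setminus J))=0$.

Choose an irreducible $\operatorname{Aut}(A)$-subspace $V_\lambda[A]\subset M(\rho\otimes A)$. Transport it by bijections to all sets of the same size. With $\tau=\mathcal F(\rho)$, define a map on the summands of (2.5) by

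$$\Psi(f\otimes v)=(f\otimes1_A)v\in M(x).$$

It is isometric on each summand, and it commutes with bijections and with the $a_\beta$.

Let $g:\sigma\to(J,n)$, where $\sigma$ is rigid and $J\subset S$ meets $A$. We claim that

$$(g^*\otimes1)(f\otimes1_A)v=0. \tag{2.7}$$

The morphism on the left is $c\otimes1_{A\setminus J}$, where $c$ is the contraction of $f$ and $g$ along $(J\setminus A,n)$. Lemma 2a gives $c=c\,(r_{J\cap A}\otimes1_\rho)$, and (2.7) follows from (2.6).

First apply (2.7) to $g:\rho\to x\setminus A'$, where $A'\ne A$ and $|A'|=|A|$. It shows that different summands have orthogonal images, so $\Psi$ is isometric.

Next apply (2.7) to $g=a_\beta$. It shows that $\Psi$ commutes with $a_\beta^*$ on the summands where $A$ meets the image of $\beta$. On the other summands this is obvious. Thus $\Psi$ is an embedding of modules. ∎

### 2.5 Proof of the main theorem

*Proof of Theorem 1.* An element $\zeta\in\mathbb T^\Sigma$ acts on $\mathcal F_\lambda(x)$ by $\zeta^{\deg x-|\lambda|}$. So $M_{\lambda,\tau}$ is concentrated in degree $\deg\tau+|\lambda|$. The associated representation of $G$ is $\pi(\xi,\lambda,\tau)$. Part 1 now follows from Propositions 1, 3, and 4.

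The module of an admissible factor representation has a central character. By Propositions 2 and 3, this character comes from a minimal vacuum, unique up to isomorphism. Proposition 4 gives parts 2 and 3. ∎

**Corollary 1.** *For a minimal vacuum $\xi$, the groups $G$ and $Q$ generate the commutants of each other in $H(\xi,\lambda)$.*

Indeed, $H(\xi,\lambda)=\bigoplus_\tau\tau\otimes\pi(\xi,\lambda,\tau)$, and the nonzero second factors are irreducible and pairwise inequivalent.

**Remark.** Suppose that there is one type, with cell $B$. Then $Q$ is generated by the torus and the stabilizer $Q_0=\ker\chi$ of the vacuum vector. The torus acts on $H(\xi,\lambda)$ by scalars, so we may replace $Q$ by $Q_0$ in Corollary 1. For $S(\infty)^3$, $\lambda=\emptyset$, and a vector in a tensor product of three ordinary Hilbert spaces, this is the duality conjectured by Neretin in a footnote of [9, §5].

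**Corollary 2.** *Let $\Omega_0=\emptyset$. The spherical functions of $(G,K)$ are exactly the functions*

$$\phi_\xi(g)=\langle g\,\xi^m,\xi^m\rangle,\qquad g\in\operatorname{Aut}(\Omega_m),$$

*where $\xi$ is a minimal vacuum and $\xi^m\in\mathcal F[\Omega_m]$ is the product of the vectors $\xi_t$ over all cells of $\Omega_m$. Two such functions coincide if and only if the vacua are isomorphic.*

Indeed, the space of $K$-invariants in $\pi(\xi,\lambda,\tau)$ is $\operatorname{Hom}_Q(\tau,\mathcal F_\lambda[\emptyset])$. It is nonzero only when $\lambda=\emptyset$ and $\tau$ is trivial.

## 3. Examples and approximation

### 3.1 The previously known cases

With one type, we may replace $\tau$ by its restriction $\tau_0$ to $Q_0$. Then $\tau_0$ is any irreducible representation of $Q_0$ such that

$$\tau_0(\zeta)=\zeta^{|\Omega_0|-|\lambda|}\quad\text{for all }\zeta\in\mathbb T^\Sigma\text{ with }\zeta^{|B|}=1. \tag{3.1}$$

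*The pair $(S(\infty)^2,\operatorname{diag}S(\infty))$.* There are two colors $\pm$, and

$$\xi\in W[+]\otimes W[-]\ \oplus\ W[+-].$$

The Schmidt decomposition of the first component has coefficients $\sqrt{\alpha_i}$ in the even spaces and $\sqrt{\beta_j}$ in the odd spaces. The second component has squared norm $1-\sum\alpha_i-\sum\beta_j$. These are Thoma's parameters.

Let $\nu(x)$ be the multiplicity of $x$ among the numbers $\alpha_i,-\beta_j$. Then $Q_0=\prod_xU(\nu(x))$. An irreducible representation of $U(\nu(x))$ is given by two Young diagrams $\Lambda^\pm(x)$ having at most $\nu(x)$ rows together. Put $\Lambda^\pm(0)=\lambda_\pm$. Then (3.1) says that

$$\sum_x|\Lambda^+(x)|=\sum_x|\Lambda^-(x)| .$$

After transposing the diagrams with $x<0$, this is the parameter set of [11, Theorem 3].

*The pairs with $K=S(2)\wr S(\infty)$.* The component of $\xi$ in the tensor square is symmetric on the even space and skew-symmetric on the odd space. So $\nu(x)$ is even for $x<0$. The group $Q_0$ is the product of the groups $O(\nu(x))$ for $x>0$ and the compact symplectic groups of $\mathbb C^{\nu(x)}$ for $x<0$.

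Transposing again for $x<0$, we label the irreducible representations by diagrams with

$$\Lambda'(x)_1+\Lambda'(x)_2\le\nu(x)\ \ (x>0),\qquad \Lambda(x)_1\le\nu(x)/2\ \ (x<0).$$

With $\Lambda(0)=\lambda$, condition (3.1) fixes the parity of $\sum_x|\Lambda(x)|$. This is the parameter set of [11, Theorem 5].

*Young subgroups.* A minimal vacuum is a Gram matrix of unit vectors $\xi_t$, taken up to the phases of these vectors. Join $t$ and $t'$ when $\langle\xi_t,\xi_{t'}\rangle\ne0$. Then $Q$ is a product of circles, one for each connected component of this graph. So a representation is given by a Gram matrix, a Young diagram, and integers attached to the components, as in [1,10].

### 3.2 Two new cases

For $(S(\infty)^3,\operatorname{diag}S(\infty))$, a vacuum is an even unit vector in

$$W_1\otimes W_2\otimes W_3\ \oplus\ W_{12}\otimes W_3\ \oplus\ W_{13}\otimes W_2\ \oplus\ W_{23}\otimes W_1\ \oplus\ W_{123}.$$

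Here the seven super Hilbert spaces are independent of each other. The spherical representations correspond to these vectors, taken up to even unitary transformations of the seven spaces and removal of unused subspaces. The other irreducible representations require in addition three Young diagrams and a representation of the stabilizer.

For $(S(3\infty),S(3)\wr S(\infty))$, take the even space $\mathbb C^{27}$ on single points, and let $\xi$ be the normalized $E_6$-invariant symmetric cubic tensor. Then $Q_0$ is the compact simply connected group $E_6$. The irreducible admissible representations with this central character correspond to the pairs $(\lambda,\tau_0)$ such that the center $\mathbb Z/3$ acts in $\tau_0$ by $\zeta^{-|\lambda|}$.

### 3.3 Approximation by tensor products

Call a vacuum *elementary* if $W[I]$ is finite-dimensional when $I$ is a point and zero otherwise. Then $H(\xi,\emptyset)$ is an infinite super tensor product of the kind considered in [6,12].

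**Theorem 2.** *Every diagonal matrix element of an irreducible admissible representation is a pointwise limit of diagonal matrix elements of representations $H(\xi',\emptyset)$ with $\xi'$ elementary. If $\Omega_0=\emptyset$, every spherical function is a pointwise limit of functions $\phi_{\xi'}$ with $\xi'$ elementary.*

*Proof.* A minimal species is separable. For $\lambda\neq\emptyset$, enlarging $W$ to $W\oplus V_\lambda$ embeds $H(\xi,\lambda)$ in a representation with $\lambda=\emptyset$. So it suffices to treat $H(\xi,\emptyset)$ for a separable, possibly non-minimal, vacuum. By density, it suffices to approximate $\langle gv,v\rangle$ for $v\in\mathcal F[\Omega_m]$ and $g\in\operatorname{Aut}(\Omega_n)$, with $n\ge m$ fixed.

Let $Y$ be a separable super Hilbert space with both parts infinite-dimensional. Both parts of $Y^{\otimes I}$ contain infinitely many copies of the regular representation of $\operatorname{Aut}(I)$. Hence there are even isometries $W[I]\to Y^{\otimes I}$ compatible with bijections. For a partition $P$ of $S$, let $j_P$ be their tensor product over the blocks, and put

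$$\gamma_P=\bigotimes_{I\in P}\Big(N^{-1/2}\sum_{k=1}^Ne_k^{\otimes I}\Big)\in(\mathbb C^N)^{\otimes S}.$$

Here $\mathbb C^N$ is even, with orthonormal basis $e_k$. Define

$$\Phi_N:\mathcal F[S]\to(Y\otimes\mathbb C^N)^{\otimes S}$$

on the summand $P$ by $\Phi_Nw=j_Pw\otimes\gamma_P$. These maps are even, respect products, and commute with bijections.

For $P\ne P'$, let $P\vee P'$ be the finest common coarsening, and let $\#$ count blocks. Then

$$\langle\gamma_P,\gamma_{P'}\rangle=N^{\#(P\vee P')-(\#P+\#P')/2}\le N^{-1/2}.$$

Consequently $\langle\Phi_Nw,\Phi_Nw'\rangle\to\langle w,w'\rangle$ for all $w,w'$.

Put $\xi_t'=\Phi_N\xi_t/\|\Phi_N\xi_t\|$ for the finitely many types occurring in $\Omega_n$. For the other types, take a tensor power of an even unit vector. The matrix element of $\Phi_Nv$ then tends to $\langle gv,v\rangle$ on $\operatorname{Aut}(\Omega_n)$.

Finally, apply to every tensor factor an even finite rank projection of $Y\otimes\mathbb C^N$, strongly close to $1$, and normalize again. This makes $\xi'$ elementary and changes the matrix element arbitrarily little. Taking $m=0$ and $v=1$ gives the assertion about spherical functions. ∎

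## 4. Concluding remarks

Okounkov's operator $A_1$ is the word $a_\beta^*s\,a_\beta$, where $s$ transposes a given point with a point of the added cell. This word is thick. His theorem on the discreteness of the spectrum of $A_1$ therefore corresponds to Lemma 1. His integrality theorem corresponds to the existence of a fiber functor.

In the cases of Section 3.1, the vacuum is described by matrices, which have simple normal forms. For cells with three or more points, the vacua include arbitrary tensors up to unitary equivalence. By Corollary 2, inequivalent minimal tensors give inequivalent representations, so any parameterization of the admissible dual has to contain these orbit spaces.
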